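\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\F}{\mathbb F}
\newcommand{\I}{\mathcal I}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prob}{Problem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\begin{document}

\title[Simple groups with bounded generation]{Finitely presented simple groups\\ with bounded generation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an infinite finitely presented simple group can be a product of finitely many cyclic subgroups, and can in addition have Kazhdan's property~(T). The example is the Steinberg group $\St(5,L\otimes L)$, where $L$ is the binary Leavitt algebra over $\F_2$. We also prove bounded generation for a large class of twisted Brin--Thompson groups. As a consequence, every hyperbolic group embeds into a finitely presented boundedly generated simple group.

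The main ingredients are a comparison theorem for the unstable $\K_2$ of purely infinite simple rings, and an exponential parametrisation of the ring $L\otimes L$.
\end{abstract}

\maketitle

\section*{Introduction}

A group $G$ is called {\bf boundedly generated} if
$$G=\langle g_1\rangle\langle g_2\rangle\cdots\langle g_k\rangle$$
for some $g_1,\ldots,g_k\in G$. For matrix groups and Steinberg groups over a ring $R$ there is a companion notion. Such a group is {\bf boundedly elementarily generated} if its elements are products of a bounded number of generators $x_{ij}(r)$, $r\in R$. In the present paper we are concerned with the following existence problem: {\it can an infinite finitely presented simple group be boundedly generated?}

The classical boundedly generated groups, starting with $\mathrm{SL}(n,\mathbb Z)$, $n\ge3$, treated by David Carter and Gordon Keller \cite{CK}, have plenty of finite quotients. Moreover, L\'aszl\'o Pyber and Dan Segal \cite{PS} showed that every infinite residually finite boundedly generated group has an infinite linear quotient. For simple groups, the closest results are the following.

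\smallskip
$\bullet$ Alexey Muranov \cite{Mur} constructed an infinite simple boundedly generated group. He uses small cancellation and imposes infinitely many relations, which force the elements, one after another, into a fixed product of cyclic subgroups.

\smallskip
$\bullet$ Pierre-Emmanuel Caprace and Bertrand R\'emy \cite{CR} found infinite finitely presented simple groups with property~(T) among Kac--Moody groups. These are not boundedly generated, since their spaces of homogeneous quasimorphisms are infinite dimensional \cite{CF}.

\smallskip
To our knowledge, the finitely presented case has remained open. We solve it with an explicit example. Let
$$L=\F_2\langle s_0,s_1,s_0^*,s_1^*\mid s_i^*s_j=\delta_{ij},\ s_0s_0^*+s_1s_1^*=1\rangle$$
be the Leavitt algebra. All tensor products are taken over $\F_2$.

\begin{maintheorem}\label{A}
The group $\St(5,L\otimes L)$ is isomorphic to the unit group of $L\otimes L$. It is infinite, simple and finitely presented, has property {\rm(T)}, and is boundedly generated.
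\end{maintheorem}

The properties in Theorem~\ref{A} belong naturally to two different groups. Simplicity and bounded generation are proven for the elementary group $\E(n,R)$, whereas it is the Steinberg group that comes with a finite presentation.

To pass between the two we use the idea of Boris Kunyavski\u\i, Andrei Lavrenov, Eugene Plotkin and Nikolai Vavilov \cite{KLPV}, who lifted bounded elementary generation from arithmetic Chevalley groups to their Steinberg groups. They derive from surjective stability that the unstable $\K_2$ is central, identify it with the stable $\K_2$, and then invoke finiteness of the latter. Their stability theorems concern Dedekind rings, while our rings have infinite stable rank. Nevertheless, the same plan can be carried out.

Call a ring $R$ {\it admissible} if it contains $L$ as a unital subring, and for every $a\ne0$ there are $p,q\in R$ with $paq=1$.

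\begin{maintheorem}\label{B}
Let $R$ be an admissible ring.

{\rm1)} For $n\ge3$ the group $\E(n,R)$ is the kernel of $\GL(n,R)\to\K_1(R)$, and each of its elements is a product of at most $2n^2+72$ elementary matrices.

{\rm2)} For $n\ge5$ the group $\K_2(n,R)$ is central in $\St(n,R)$, and the map $\K_2(n,R)\to\K_2(R)$ is an isomorphism. In particular, if $\K_2(R)$ is finite, then $\St(n,R)$ is boundedly elementarily generated.
\end{maintheorem}

Over $\mathbb Z$ the root subgroups are cyclic, so bounded elementary generation is all one needs. Here they are infinite groups of exponent $2$. The remaining step is to show that the whole ring $L\otimes L$ is the set of values of a single expression
$$a_0u_1^{m_1}a_1\cdots u_8^{m_8}a_8,$$
in which only the integers $m_i$ vary, see Theorem~\ref{D}. We think of the two tensor factors as two stacks, and of a power of an element as a run of a machine. For the Brin--Thompson group $2V$ this point of view was used by James Belk and Collin Bleak \cite{BB} to prove undecidability results, and by Antonin Callard and Ville Salo \cite{CS} to find distorted elements.

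A reversible version of this step applies to the twisted Brin--Thompson groups $SV_G$ of Belk and Matthew Zaremsky \cite{BZ}. It needs no $\K$-theory and says nothing about property~(T), but it gives many further examples.

\begin{maintheorem}\label{C}
Let a finitely generated group $G$ act faithfully on a set $S$ with finitely many orbits and at least five fixed points. Then the simple group $SV_G$ is boundedly generated. Consequently, every subgroup of a finitely presented twisted Brin--Thompson group embeds into a finitely presented boundedly generated simple group.
\end{maintheorem}

The first assertion covers the groups $nV$, $n\ge5$. The second one applies to all hyperbolic groups by \cite{BBMZ}, and to $\mathrm{Aut}(F_n)$ by \cite{BFHZ}.

In \S~1 we fix notation and state the results we quote. In \S~2 we treat the elementary groups, and in \S~3 we compare the $\K_2$-functors, which completes the proof of Theorem~\ref{B}. Theorems~\ref{A} and~\ref{C} are proven in \S~4 and \S~5, respectively. In \S~6 we record one more consequence and two problems.

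\section{Notation and preliminaries}

Rings are associative with $1$, and $R^n$ is the right module of columns with the standard basis $e_1,\ldots,e_n$. We put $[g,h]=ghg^{-1}h^{-1}$.

\subsection{Steinberg groups}
For $n\ge3$ the group $\St(n,R)$ has generators $x_{ij}(r)$, where $1\le i\ne j\le n$ and $r\in R$, and relations
$$x_{ij}(r)x_{ij}(r')=x_{ij}(r+r'),\qquad [x_{ij}(r),x_{jk}(r')]=x_{ik}(rr')\quad(i\ne k),$$
$$[x_{ij}(r),x_{kl}(r')]=1\quad(j\ne k,\ i\ne l).$$
The same symbols denote the elementary matrices, which generate $\E(n,R)$. The kernel of the projection $\pi\colon\St(n,R)\to\E(n,R)$ is $\K_2(n,R)$, and $\K_2(R)=\varinjlim\K_2(n,R)$.

The following facts are classical. See the proofs of Theorems~5.1 and~5.10, and \S~9, in \cite{Mil}.

\begin{lm}\label{classical}
Let $R$ be a ring and $n\ge5$.

{\rm1)} The image of $\K_2(n-1,R)$ in $\St(n,R)$ is central.

{\rm2)} If $\K_2(n,R)$ is central, then $\pi$ is the universal central extension, so that $\K_2(n,R)=H_2(\E(n,R),\mathbb Z)$.

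{\rm3)} If $2=0$ in $R$, then $(i\,j)\mapsto w_{ij}=x_{ij}(1)x_{ji}(1)x_{ij}(1)$ defines a homomorphism $\mathrm{Sym}(n)\to\St(n,R)$ lifting the permutation matrices. Conjugation by $w_{ij}$ interchanges the indices $i$ and $j$ in the generators.
\end{lm}

The next two statements are due to Sava Krsti\'c and James McCool \cite{KM}, and to Mikhail Ershov and Andrei Jaikin-Zapirain \cite{EJ}, respectively.

\begin{lm}\label{fpT}
{\rm1)} If $R$ is a finitely presented ring and $n\ge4$, then $\St(n,R)$ is finitely presented.

{\rm2)} If $R$ is a finitely generated ring and $n\ge3$, then $\E(n,R)$ has property {\rm(T)}.
\end{lm}

\subsection{The Leavitt algebra}
For a binary word $w=w_1\ldots w_l$ put $s_w=s_{w_1}\cdots s_{w_l}$ and $s_w^*=s_{w_l}^*\cdots s_{w_1}^*$. Then $s_u^*s_{uv}=s_v$, and $s_u^*s_v=0$ if neither of $u,v$ is a prefix of the other. The elements $s_us_v^*$ span $L$.

If $w_1,\ldots,w_m$ is a complete prefix code, then $s_{w_i}^*s_{w_j}=\delta_{ij}$ and $\sum s_{w_i}s_{w_i}^*=1$. So for every ring $R\supseteq L$ and every $m\ge1$ we have isomorphisms of modules and of rings
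\begin{equation}\label{iso}
R^m\cong R,\qquad \mathrm M(m,R)\cong R,\quad (r_{ij})\mapsto\sum s_{w_i}r_{ij}s_{w_j}^*.
\end{equation}
The algebra $L$ is central simple over $\F_2$, see \cite{AAS}, and hence so is $L\otimes L$. The stable $\K$-theory of the latter was computed by Pere Ara and Guillermo Corti\~nas \cite{AC}.

\begin{lm}\label{AC}
One has $\K_1(L\otimes L)=\K_2(L\otimes L)=0$.
\end{lm}

The following fact is standard, and we include the short proof.

\begin{lm}\label{adm}
If $A$ is a simple $\F_2$-algebra, then $L\otimes A$ and $L\otimes L\otimes A$ are admissible.
\end{lm}

\begin{proof}
Admissible rings are simple, so it suffices to treat $L\otimes A$. Let $a\ne0$. Since $\sum_{|v|=m}s_vs_v^*=1$, for large $m$ there is a word $v$ of length $m$ with $0\ne as_v=\sum_us_u\otimes c_u$. Multiply on the left by $s_u^*$, where $u$ is a shortest word with $c_u\ne0$. We get an element
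$$1\otimes c+\sum_{1\le|u|\le k}s_u\otimes c'_u,\qquad c\ne0.$$
For $1\le|u|\le k$ the word $w=0^k1$ is not a prefix of $uw$. Hence multiplication by $s_w^*$ on the left and by $s_w$ on the right leaves $1\otimes c$. Finally, write $\sum p_icq_i=1$ in $A$. For a prefix code $(w_i)$ we obtain
$\big(\sum s_{w_i}^*\otimes p_i\big)(1\otimes c)\big(\sum s_{w_i}\otimes q_i\big)=1$.
\end{proof}

\subsection{Frames}
Let $R$ be admissible. A column $v$ is {\it unimodular} if $\varphi v=1$ for some row $\varphi$. Every non-zero column has a unimodular multiple $vq$, and then $q$ is left invertible.

A sequence $(v_1,\ldots,v_k)$ in $R^n$ is called a {\it frame}, or a $k$-frame, if the corresponding map $R^k\to R^n$ is split injective and {\it not surjective}. Subsequences of frames are frames. Replacing $v_i$ by $v_iq$, with $q$ left invertible, will be called {\it shrinking}. It takes frames to frames.

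\begin{lm}\label{trans}
Any complement $Q$ to the span of a frame is isomorphic to $R$. In particular, every frame extends to a longer one, and $\GL(n,R)$ is transitive on $k$-frames for each $k$.
\end{lm}

\begin{proof}
Since $Q\ne0$, it contains a unimodular column, so $Q\cong Q'\oplus R$. By \eqref{iso},
$Q\cong Q'\oplus R^{k+1}\cong Q\oplus R^k\cong R^n\cong R$.
\end{proof}

\section{Uniform bounded elementary generation}

In this section we prove the first part of Theorem~\ref{B} and simplicity of the elementary group. Without the bounds, such results on $\K_1$ of purely infinite simple rings are known, see \cite{AGP}.

\subsection{Reduction to the corner}

\begin{lm}\label{gauss}
Let $R$ be admissible and $n\ge2$. Any $g\in\GL(n,R)$ can be brought to the form $h\oplus1$, $h\in\GL(n-1,R)$, by at most $3n$ elementary transformations.
\end{lm}

\begin{proof}
The column $v=ge_n$ is unimodular, and $\psi v=0$ for the first row $\psi$ of $g^{-1}$. Multiplying $\psi$ on the left by an element of $R$, we may assume that $\psi_jq=1$ for some $j$ and $q$. The left ideal $I=\sum_{i\ne j}Rv_i$ contains $\psi_jv_j$. It is generated by $c=\sum_{i\ne j}s_{w_i}v_i$, where $(w_i)$ is a prefix code.

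By $n-1$ elementary transformations replace $v_j$ by
$$v_j'=v_j+q(c-\psi_jv_j).$$
Then $\psi_jv_j'=c$, so $Rv_j'$ contains $I$, and hence also $v_j$. Thus $v_j'$ is left invertible. At most two further transformations make the last entry of the column equal to $1$. Another $2(n-1)$ clear the rest of the last column and of the last row.
\end{proof}

\subsection{The corner}
The next proof uses the two commutator trick of Keith Dennis and Leonid Vaserstein \cite{DV}.

\begin{lm}\label{corner}
Let $R\supseteq L$ be any ring, and let a unit $u\in R$ have trivial class in $\K_1(R)$. Then $\diag(u,1,1)$ is a product of at most $72$ elementary matrices.
\end{lm}

\begin{proof}
For some $k\ge2$ we have $u\oplus1_{k-1}=c_1\cdots c_m$, where the $c_i$ are commutators in $\GL(k,R)$. Write
\begin{equation}\label{two}
\diag(c_1\cdots c_m,1,\ldots,1)=\diag(c_1,\ldots,c_m)\,\diag(d_1,\ldots,d_m).
\end{equation}
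The first factor is a commutator. Since $d_m\cdots d_1=1$, the second one is the commutator of $\diag(d_1,d_2d_1,\ldots,d_m\cdots d_1)$ with the cyclic permutation of the blocks. Merging all coordinates but the first by \eqref{iso}, we see that $\diag(u,1)$ is a product of two commutators in $\GL(2,R)$.

For $a\in\GL(2,R)$ put $d(a)=a\oplus a^{-1}$. By the Whitehead lemma this is a product of six block unitriangular matrices, and
\begin{equation}\label{wh}
[a,b]\oplus1=d(a)\,d(b)\,d\big((ba)^{-1}\big).
\end{equation}
So $\diag(u,1,1,1)$ is a product of $36$ block unitriangular matrices with blocks of size $2$. After the last two coordinates are merged, each of them becomes a product of two elementary matrices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}, part 1]
By Lemma~\ref{gauss}, at most $3(2+\cdots+n)\le2n^2$ elementary transformations reduce $g\in\GL(n,R)$ to $\diag(u,1,\ldots,1)$. If the class of $g$ in $\K_1(R)$ is trivial, apply Lemma~\ref{corner}.
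\end{proof}

The proof also shows that every class in $\K_1(R)$ is represented by a unit of $R$. Hence the class of a matrix can be corrected on a complement to a frame. By Lemma~\ref{trans}, {\it the group $\E(n,R)$, $n\ge3$, is transitive on $k$-frames.}

\subsection{Simplicity}
The following is a special case of known descriptions of normal subgroups, see \cite{Pre}. We give a direct argument.

\begin{lm}\label{simple}
Let $R$ be admissible and $n\ge3$. Then every proper normal subgroup of $\E(n,R)$ consists of scalar matrices with entries in the centre of $R$.
\end{lm}

\begin{proof}
Suppose a normal subgroup $N$ contains an element $g$ not of this form. Then $g$ fails to commute with some $x_{ij}(r)$. Let $a=(g^{-1})_{ji}$.

We may assume that $raz=0$ for some left invertible $z$. This is clear if $a=0$. Otherwise take $paq=1$ and put $\varepsilon=aqs_0s_0^*p$. Then $\varepsilon aqs_1=0$ and $(1-\varepsilon)aqs_0=0$, and we can replace $r$ by one of $r\varepsilon$, $r(1-\varepsilon)$.

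Now $[g,x_{ij}(r)]\ne1$ fixes the $1$-frame $e_iz$. By transitivity, $N$ contains a non-trivial matrix $\left(\begin{smallmatrix}h&0\\ b&1\end{smallmatrix}\right)$. If $h\ne1$, take its commutator with a suitable $\left(\begin{smallmatrix}1&0\\ c&1\end{smallmatrix}\right)$. Thus we may assume that $h=1$, and then $b_l\ne0$ for some $l<n$.

Let $k\ne l,n$. Successive commutators with $x_{lk}(q)$ and $x_{ln}(p)$ show that $x_{lk}(pb_lq)\in N$ for all $p,q\in R$. Hence $N$ contains $x_{lk}(R)$, and so all elementary matrices.
\end{proof}

\section{Comparison theorem for $\K_2$: proof of Theorem B}

Throughout this section $R$ is admissible and $n\ge5$. As in the work of Wilberd van der Kallen \cite{vdK}, we derive stability from the connectivity of a complex of unimodular sequences. Shrinking takes the place of the stable rank condition.

\subsection{The complex of frames}

\begin{lm}\label{gp}
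Any $1$-frames $v_1,\ldots,v_m$, not necessarily distinct, can be shrunk so that together they form a frame.
\end{lm}

\begin{proof}
By induction we may assume that $(v_1,\ldots,v_{m-1})$ is a frame, with span $W$ and a complement $Q$. If the component $v$ of $v_m$ in $Q$ is non-zero, choose $q$ with $vq$ unimodular, and replace $v_m$ by $v_mqs_0$. The factor $s_0$ guarantees that the span remains proper.

Otherwise $v_m=\sum v_ia_i$, and $pa_iq=1$ for some $i,p,q$. Replace $v_m$ by $v_mqs_0$ and $v_i$ by $v_ia_iqs_1$. Modulo the remaining $v_j$, these two columns form a basis of the direct summand $v_ia_iqR$ of $v_iR$. So the new sequence is a basis of a direct summand of $W$.
\end{proof}

Let $\mathcal F$ be the simplicial complex whose simplices are the finite subsets of $R^n$ that form frames.

\begin{lm}\label{sc}
The complex $\mathcal F$ is connected and simply connected.
\end{lm}

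\begin{proof}
Each vertex $v$ has a neighbour, and this neighbour is adjacent to all shrinkings of $v$. By Lemma~\ref{gp}, any two vertices have adjacent shrinkings. So $\mathcal F$ is connected. A sequence $(v,v_1,\ldots,v_k)$ is a frame exactly when the images of the $v_i$ form a frame in $R^n/vR\cong R^n$. Hence the same argument shows that the link of $v$ is connected.

Consider a closed edge path $v_1,\ldots,v_m$, with indices modulo $m$. Join $v_{i-1}$ to $v_{i+1}$ by a path in the link of $v_i$. This path also lies in the link of any shrinking $v_iq$. Therefore replacing $v_i$ by $v_iq$ does not change the free homotopy class. By Lemma~\ref{gp}, such replacements move the closed path into a single simplex.
\end{proof}

\subsection{Surjective stability and centrality}

\begin{lm}\label{surj}
The map $\K_2(n-1,R)\to\K_2(n,R)$ is surjective. In particular, $\K_2(n,R)$ is central in $\St(n,R)$.
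\end{lm}

\begin{proof}
Let $Z$ be the image of this map. It is central by Lemma~\ref{classical}. Let $P_k\le\St(n,R)$ be generated by all $x_{ij}(r)$ with $j\ne k$.

By the first part of Theorem~\ref{B}, applied to $n-1$ and $n-2$, the group $\pi(P_n)$ is the stabiliser of $e_n$ in $\E(n,R)$, and $\pi(P_n\cap P_{n-1})$ is the stabiliser of $(e_n,e_{n-1})$. Every element of $P_n$ is a product of an element coming from $\St(n-1,R)$ and an element $\prod_jx_{nj}(r_j)$. So $P_n\cap\ker\pi=Z$. Being central, $Z$ also lies in the conjugate subgroup $P_{n-1}$.

Put $X=\St(n,R)/P_n$. Let $p_n\in X$ be the base point, and $p_i=w_{in}p_n$ for $i<n$. The stabiliser of $p_i$ is $P_i$. The copy of $\mathrm{Sym}(n)$ from Lemma~\ref{classical} permutes the $p_i$ in the natural way, since $\mathrm{Sym}(n-1)$ lies in $P_n$.

Make $X$ a two-dimensional complex whose edges and triangles are the translates of $\{p_n,p_{n-1}\}$ and $\{p_n,p_{n-1},p_{n-2}\}$. It is connected, because $P_n$ and $w_{n-1,n}$ generate $\St(n,R)$. The rule $gp_n\mapsto\pi(g)e_n$ defines an equivariant simplicial map $\rho$ from $X$ to the $2$-skeleton of $\mathcal F$.

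The neighbours of $p_n$ are the points $gp_{n-1}$, $g\in P_n$. By transitivity on $2$-frames, they map onto the neighbours of $e_n$. They do so injectively: if $g\in P_n$ and $\pi(g)e_{n-1}=e_{n-1}$, then $g\in(P_n\cap P_{n-1})Z\subseteq P_{n-1}$. By transitivity on $3$-frames, every triangle at $e_n$ lifts to a triangle at $p_n$.

Thus $\rho$ is a covering, and by Lemma~\ref{sc} it is bijective. Hence $\ker\pi$ fixes $p_n$, which gives $\ker\pi=P_n\cap\ker\pi=Z$.
\end{proof}

\subsection{Injective stability}
For our rings injectivity follows from surjectivity.

\begin{proof}[Proof of Theorem~\ref{B}, part 2]
By Lemmas~\ref{classical} and~\ref{surj}, the map $\K_2(n,R)\to\K_2(n+1,R)$ is identified with
$$\sigma\colon H_2(\E(n,R),\mathbb Z)\to H_2(\E(n+1,R),\mathbb Z),$$
and it is surjective. Choose an isomorphism $\alpha\colon R^{n+1}\to R^n$. Conjugation by $\alpha$ preserves classes in $\K_1(R)$, so it identifies $\E(n+1,R)$ with $\E(n,R)$. Thus $\iota(g)=\alpha(g\oplus1)\alpha^{-1}$ is an endomorphism of $\E(n,R)$ which induces a surjection $\iota_*$ on $H_2$.

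Since $R^2\cong R$, we have $\iota^2(g)=\beta(g\oplus1)\beta^{-1}$ for another isomorphism $\beta\colon R^{n+1}\to R^n$. So $\iota^2$ is obtained from $\iota$ by conjugation by $\beta(1_n\oplus u)\alpha^{-1}$, where $u$ is any unit. For a suitable $u$ this matrix lies in $\E(n,R)$. Therefore $\iota_*^2=\iota_*$.

A surjective idempotent is the identity. So $\sigma$ is bijective for all $n\ge5$, and $\K_2(n,R)=\K_2(R)$. If this group is finite, the elementary width of $\St(n,R)$ exceeds that of $\E(n,R)$ by at most the largest length of an element of $\K_2(n,R)$.
\end{proof}

For Leavitt algebras themselves, the relation between finite presentability of the unit group and the unstable $\K_2$ is studied by Huynh Viet Khanh and Vo Hoang Thanh \cite{KT}. We claim no priority for Theorem~\ref{B} in the case $R=L$.

\section{From root subgroups to cyclic subgroups:\\ proof of Theorem A}

\subsection{A binary counter}
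Consider the following element of $L\otimes L$:
$$\kappa=s_1^*\otimes s_{00}s_0^*+s_1s_0^*\otimes s_1s_0^*+s_0\otimes s_1s_{10}^*+1\otimes s_{01}s_{11}^*.$$
Write $(u,v)$ for $s_u\otimes s_v$. Left multiplication by $\kappa$ acts by the rules
\begin{equation}\label{rules}
\begin{aligned}
(1u,0v)&\mapsto(u,00v), &\qquad (0u,0v)&\mapsto(1u,1v),\\
(u,10v)&\mapsto(0u,1v), &\qquad (u,11v)&\mapsto(u,01v).
\end{aligned}
\end{equation}

\begin{lm}\label{counter}
For every binary word $w$ of length $l$ there is $m\ge0$ such that
$$s_w\otimes1=(1\otimes s_{01}^*)\,\kappa^m\,(1\otimes s_{01})\,(s_0\otimes1)^l.$$
\end{lm}

\begin{proof}
In $j$, $1$, $j$ and $1$ steps, respectively, the rules give
$$(1^j0u,01)\mapsto(0u,0^{j+1}1)\mapsto(1u,10^j1)\mapsto(0^j1u,11)\mapsto(0^j1u,01).$$
This adds $1$ to a binary number written with its least significant digit first. Starting from $(0^l,01)$ we thus reach every $(w,01)$ with $|w|=l$.
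\end{proof}

\subsection{Exponential parametrisation}

\begin{maintheorem}\label{D}
Let $A$ be a finitely generated $\F_2$-algebra and $R=L\otimes L\otimes A$. Then there are elements $a_0,\ldots,a_8\in R$ and units $u_1,\ldots,u_8\in R$ such that
$$R=\{a_0u_1^{m_1}a_1\cdots u_8^{m_8}a_8\mid m_1,\ldots,m_8\ge0\}.$$
\end{maintheorem}

\begin{proof}
Say that a subset of $R$ has {\it depth} $k$ if it is contained in
$$\{a_0t_1^{m_1}a_1\cdots t_k^{m_k}a_k\mid m_1,\ldots,m_k\ge0\}$$
for some fixed $a_i,t_i\in R$, where the $t_i$ need not be units. Depths add under multiplication of sets. By \eqref{iso}, if $t$ is a square matrix over $R$ and $i,j$ are fixed, then the set of entries $(t^m)_{ij}$, $m\ge0$, has depth $1$. Interchanging the two factors $L$ preserves depth.

\smallskip
{\it Step 1: words.} By Lemma~\ref{counter}, the set of all $s_w\otimes1$ has depth $2$.

\smallskip
{\it Step 2: sums of words.} Encode three symbols $0$, $1$, $\#$ by the words $00$, $01$, $1$, respectively, and put
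$$\varepsilon=(s_{00}^*+s_{01}^*+s_1^*)\otimes1,\qquad \delta=s_1^*\otimes1,\qquad \mu=s_{00}^*\otimes s_0+s_{01}^*\otimes s_1.$$
On an encoded string in the first factor, $\varepsilon$ deletes the first symbol. The element $\delta$ deletes it if it is $\#$, and gives zero otherwise. The element $\mu$ moves it to the second factor if it is $0$ or $1$, and gives zero otherwise. For
$$t=\begin{pmatrix}\varepsilon&0&0\\ \delta&\mu&0\\ 0&\delta&\varepsilon\end{pmatrix}
\qquad\text{we have}\qquad
(t^m)_{31}=\sum_{i+j+k=m-2}\varepsilon^k\delta\mu^j\delta\varepsilon^i.$$

Given binary words $w_1,\ldots,w_r$, let $w$ encode the string $\#\bar w_1\#\cdots\#\bar w_r\#$, where the bar denotes reversal. Let $m$ be the number of symbols in this string. A summand of $(t^m)_{31}$ kills $s_w\otimes1$ unless its two factors $\delta$ meet two successive occurrences of $\#$. Hence
$$(t^m)_{31}(s_w\otimes1)=\sum_{j=1}^r1\otimes s_{w_j}.$$
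So the set of all such sums has depth $3$. By symmetry, so does the set of all sums $\sum_js_{w_j}\otimes1$.

\smallskip
{\it Step 3: evaluation.} Write $R=L\otimes B$, where $B=L\otimes A$. Choose generators $b_v$ of the algebra $B$, one of them equal to $1$, indexed by the binary words $v$ of some fixed length. Put $\tau=\sum_vs_v^*\otimes b_v$. For any word $p$,
$$\tau^l(s_{v_1\ldots v_lp}\otimes1)=s_p\otimes b_{v_l}\cdots b_{v_1}.$$
Any finitely many elements of $B$ are sums of monomials in the $b_v$ of a common length $l$. By Step~2, the set of all sums $\sum_js_{p_j}\otimes c_j$, with arbitrary words $p_j$ and arbitrary $c_j\in B$, therefore has depth $4$. It contains the second factor $L$. By symmetry, the first factor $L$ also has depth $4$.

\smallskip
{\it Step 4: all elements.} Let $r_j\in L$ and $c_j\in B$. For distinct words $p_j$ of equal length,
$$\sum_jr_j\otimes c_j=\Big(\sum_jr_js_{p_j}^*\otimes1\Big)\Big(\sum_js_{p_j}\otimes c_j\Big).$$
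Thus $R$ has depth $8$.

\smallskip
{\it Step 5: passing to units.} We use an algebraic form of Sch\"affer's dilation \cite{Sch}. In the first factor $L$ consider the unit
$$f=s_{00}s_0^*+s_{01}s_{10}^*+s_1s_{11}^*,\qquad f^{-1}=s_0s_{00}^*+s_{10}s_{01}^*+s_{11}s_1^*.$$
For $t\in R$ put $u=f(1+s_{10}ts_{01}^*)$. This is a unit, since $s_{01}^*s_{10}=0$. We have $us_{01}=s_{01}t+s_{001}$ and $us_{00}=s_{000}$. By induction, $u^ms_{01}\in s_{01}t^m+s_{00}R$. Hence $t^m=s_{01}^*u^ms_{01}$ for all $m\ge0$.
\end{proof}

\subsection{End of the proof}

\begin{lm}\label{root}
For $R$ as in Theorem~\ref{D}, each root subgroup $x_{ij}(R)$ is contained in a product of $3\cdot4^5$ cyclic subgroups of $\E(3,R)$.
\end{lm}

\begin{proof}
Call $Y\subseteq R$ {\it $c$-good} if, for all $i\ne j$, the set $x_{ij}(Y)$ lies in a product of $c$ cyclic subgroups of $\E(3,R)$. A single element is $1$-good.

The set of powers of a unit $u$ is $3$-good. Indeed, let $\{i,j,k\}=\{1,2,3\}$, and let $d\in\E(3,R)$ be diagonal with entries $u,1,u^{-1}$ in the positions $i,j,k$. Then $x_{ij}(u^m)=d^mx_{ij}(1)d^{-m}$.

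If $Y$ and $Y'$ are $c$-good, then $YY'$ is $4c$-good, because $x_{ij}(yy')=[x_{ik}(y),x_{kj}(y')]$. By Theorem~\ref{D}, the ring $R$ is a product of $17\le2^5$ sets, each of which is $3$-good.
\end{proof}

\begin{maintheorem}\label{E}
Let $A$ be a finitely generated simple $\F_2$-algebra. Then the group $\E(3,L\otimes L\otimes A)$ has property {\rm(T)}, is simple modulo its centre, and is a product of fewer than $3\cdot10^5$ cyclic subgroups.
\end{maintheorem}

\begin{proof}
The ring is admissible by Lemma~\ref{adm}, so the first two claims follow from Lemmas~\ref{fpT} and~\ref{simple}. For the last one we need a {\it fixed} sequence of root subgroups, and we read it off from \S~2.

In Lemma~\ref{corner} the positions of the $72$ factors do not depend on $u$. In Lemma~\ref{gauss} they depend only on the index $j$. All values of $j$ are accommodated by the $n(n-1)$ positions for the first stage, the $n$ positions $(1,n),(n,1),\ldots,(n,n-1)$ for the second, and the $2(n-1)$ positions for the third. This gives $13$ positions for $n=3$ and $6$ for $n=2$. So the group is a product of $91$ root subgroups in a fixed order. It remains to apply Lemma~\ref{root} and to note that $91\cdot3\cdot4^5<3\cdot10^5$.
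\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $R=L\otimes L$. By Theorem~\ref{B}, Lemma~\ref{AC} and \eqref{iso},
$$\St(5,R)\cong\E(5,R)=\GL(5,R)\cong\GL(1,R)\cong\GL(3,R)=\E(3,R).$$
The ring $R$ is infinite and finitely presented. So the group on the left is infinite, and it is finitely presented by Lemma~\ref{fpT}. The group on the right has trivial centre, since the centre of $R$ is $\F_2$. By Theorem~\ref{E} with $A=\F_2$, it is simple, has property~(T), and is boundedly generated.
\end{proof}

\section{Twisted Brin--Thompson groups: proof of Theorem C}

Let $G$ act faithfully on a countable set $S$, and let $\mathfrak C=\{0,1\}^{\mathbb N}$. A {\it brick} in $\mathfrak C^S$ is the set of points with prescribed prefixes in finitely many coordinates. Let $\I$ be the set of homeomorphisms between clopen subsets of $\mathfrak C^S$ of the following kind. The domain is a finite disjoint union of bricks. On each of them the map deletes the prescribed prefixes, permutes the coordinates by an element of $G$, and inserts finitely many new prefixes. The group $\Gamma=SV_G$ consists of the elements of $\I$ whose domain and range are the whole space.

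Any two non-empty clopen sets are related by an element of $\I$. In particular, if the domain and the range of $\varphi\in\I$ are proper subsets of a clopen set $D$, then $\varphi$ extends to an element of the subgroup $\Gamma_D$ of elements supported in $D$.

The first two of the following facts are proven in \cite{BZ}, and the third one in \cite{Zar}.

\begin{lm}\label{tbt}
The group $SV_G$ is simple and contains $G$. It is finitely generated if $G$ is finitely generated and has finitely many orbits on $S$. It is finitely presented if and only if $G$ is finitely presented, has finitely generated point stabilisers, and has finitely many orbits on $S\times S$.
\end{lm}

The last three conditions are preserved when five fixed points are added to $S$, and this only enlarges $SV_G$. So it suffices to prove the first assertion of Theorem~\ref{C}. Denote five of the fixed points by $1,\ldots,5$.

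Call a subset of $\I$ {\it exponential} if there are fixed $t_1,\ldots,t_k\in\I$ such that each of its members is a restriction of some $t_1^{m_1}\cdots t_k^{m_k}$ with $m_i\ge0$. This property is preserved by products and inverses of sets.

\begin{lm}\label{exp}
The set $\Gamma$ is exponential.
\end{lm}

\begin{proof}
Let $s_w$ now denote insertion of the prefix $w$ in coordinate $1$. The rules \eqref{rules}, applied to coordinates $1$ and $2$, define an element of $\Gamma$. By the proof of Lemma~\ref{counter}, the set of all $s_w$ is exponential.

Let $\I_{12}\subseteq\I$ consist of the maps that neither depend on nor change coordinates $1$ and $2$. The group $\Gamma\cap\I_{12}=(S\setminus\{1,2\})V_G$ is finitely generated. Choose elements $g_v$ that generate it as a monoid, indexed by the binary words $v$ of a fixed length. Let $\tau\in\Gamma$ move the prefix $v$ from coordinate $1$ to coordinate $2$ and apply $g_v$. Let $\beta\in\Gamma$ move the prefix and do nothing else. For $w=v_1\ldots v_l$ we have
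$$g_{v_l}\cdots g_{v_1}=s_w^{-1}\beta^{-l}\tau^ls_w.$$
(Undoing the auxiliary computation in this way is an idea of Charles Bennett \cite{Ben}.) So $\Gamma\cap\I_{12}$ is exponential.

Any element of $\I_{12}$, conjugated by the insertion of $0$ in coordinate $5$, has proper domain and range. It therefore extends to an element of $\Gamma\cap\I_{12}$. Thus $\I_{12}$ is exponential, and likewise $\I_{34}$.

Let $g\in\Gamma$ map bricks $B_i$ to bricks $B_i'$ as in the definition. Choose distinct words $p_i$ of equal length. Let $\lambda\in\I$ insert the label $p_i$ at the front of coordinate $5$ on $B_i$. Take $m$ such that the $B_i$ involve only the first $m$ letters of coordinates $1$ and $2$. Let $c\in\I_{34}$ copy these $2m$ letters to the front of coordinate $5$. After that, the index $i$ is determined without looking at coordinates $1$ and $2$. So some $d\in\I_{12}$ inserts $p_i$ right behind the copied letters, and $\lambda=c^{-1}dc$.

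Define $\lambda'$ in the same way for the bricks $B_i'$. The map $\lambda'g\lambda^{-1}$ preserves the labels. It is a product of an element of $\I_{34}$, which changes the prefixes in coordinates $1$ and $2$ according to the label, and an element of $\I_{12}$, which does the rest. Thus $g$ is a product of eight elements of $\I_{12}$ and $\I_{34}$ in a fixed order.
\end{proof}

The remaining step uses standard commutator and fragmentation arguments, compare \cite{GG}.

\begin{proof}[Proof of Theorem~\ref{C}]
Call a subset of $\Gamma$ {\it covered} if it lies in a product of finitely many cyclic subgroups. Fix a non-empty proper clopen set $A$, and clopen sets $A\subsetneq D\subsetneq D'\subsetneq\mathfrak C^S$. We first show that $\Gamma_A$ is covered.

Transport the maps $t_i$ provided by Lemma~\ref{exp} to $D$, and extend them to elements $h_i\in\Gamma_{D'}$. Then every $g\in\Gamma_D$ agrees on $D$ with some $h\in\langle h_1\rangle\cdots\langle h_k\rangle$. Let $\sigma\in\Gamma$ be an involution that interchanges $D$ with a clopen set disjoint from $D'$ and fixes all other points. The element $g^{-1}h$ fixes the support of $\sigma$ pointwise, so $[g,\sigma]=[h,\sigma]$.

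Hence the set of all $d(g)=[g,\sigma]$, $g\in\Gamma_D$, is covered. The element $d(g)$ acts as $g$ on $D$ and as a copy of $g^{-1}$ on $\sigma D$. By \eqref{wh}, the set of commutators of $\Gamma_D$ is covered. The group $\Gamma_A\cong\Gamma$ is perfect, and $D\setminus A$ contains any finite number of disjoint copies of $A$. So \eqref{two} shows that each element of $\Gamma_A$ is a product of two commutators in $\Gamma_D$. Thus $\Gamma_A$ is covered.

Finally, partition $\mathfrak C^S$ into three non-empty clopen sets $A_1,A_2,A_3$, and let $g\in\Gamma$. Choose $j$ with $A_j\not\subseteq gA_1$, then $k\ne j$, and then $l\ne1,k$. An element supported in $A_j\cup A_k$ moves $gA_1$ to a proper subset of the complement of $A_k$. An element supported in this complement then moves it to a proper subset of $A_l$. An element supported in $A_1\cup A_l$ then returns each point of $A_1$ to its original position.

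So $g$ is a product of four elements, each of which fixes one of the $A_i$ pointwise. The union of these three pointwise stabilisers is covered. Hence so is $\Gamma$.
\end{proof}

\section{Concluding remarks}

$\bullet$ If simplicity is dropped, the method gives a finitely presented boundedly generated group that contains all finitely presented groups, and so has unsolvable word problem.

Indeed, by Higman's embedding theorem \cite{Hig} there is a finitely presented group $U$ containing all finitely generated recursively presented groups. Enlarging it, we may take it perfect. Put $R=L\otimes L\otimes\F_2[U]$. The group $\E(3,R)$ is finitely generated and recursively presented, so it embeds into $U$. Composing this embedding with $u\mapsto\diag(u,1,1)$ gives an injective endomorphism $\iota$ of $U$. By Lemma~\ref{root} and the proof of Lemma~\ref{corner}, $\iota(U)$ lies in a product of finitely many cyclic subgroups of $U$. The ascending HNN extension $\langle U,t\mid tut^{-1}=\iota(u)\rangle$ is finitely presented and equals $\langle t\rangle\,\iota(U)\,\langle t\rangle$.

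\smallskip
$\bullet$ Our counter needs two tensor factors, and the proof of Theorem~\ref{C} uses five coordinates. The smallest cases are not settled here.

\begin{prob}
Are the unit group of $L$ and the group $2V$ boundedly generated?
\end{prob}

$\bullet$ All the groups in Theorems~\ref{A} and~\ref{C} contain every finite group.

\begin{prob}
Is there a non-trivial torsion-free finitely presented simple group with bounded generation?
\end{prob}

\end{document}
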